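\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Covers of terminal threefold singularities]{Covers of terminal threefold singularities in positive and mixed characteristic}
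\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Reid's covering theorem for terminal threefold singularities to every positive and mixed characteristic. In residue characteristics $2$, $3$ and $5$ these singularities need not be Cohen--Macaulay. We prove that every complete terminal threefold singularity with algebraically closed residue field nevertheless has a finite cover by an isolated compound Du Val point. More generally, every excellent klt threefold singularity has a finite cover with Gorenstein rational singularities after a purely transcendental extension of its residue field. We give an application to the existence of small Cohen--Macaulay algebras.
\end{abstract}
\maketitle

\section{Introduction}

Terminal singularities are the singularities that one is forced to allow on minimal models. Terminal surfaces are regular, so the subject begins in dimension three. Over the complex numbers, Reid showed that this case is governed by rational double points. A $3$-dimensional local ring $S$ is called \emph{compound Du Val} if $S/(t)$ is regular or a rational double point for some nonzerodivisor $t$. Such a ring is a hypersurface of multiplicity at most $2$. By \cite{Rei80,Rei83}, every complex terminal threefold singularity has a finite cover by an isolated compound Du Val point. Mori's classification \cite{Mor85}, and much of the explicit geometry of threefolds, rests on this fact.

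Our main theorem is that such covers exist with no restriction on the characteristic. Its proof is finished in Section~\ref{sec.cDV}.

\begin{Theoremx}\label{thm.A}
Let $(R,\m,k)$ be a complete terminal local ring of dimension $3$, of equal or mixed characteristic, with $k$ algebraically closed of characteristic $p>0$. Then there is a finite extension $R\subset R'$ such that $R'$ is a compound Du Val local ring with regular punctured spectrum.
\end{Theoremx}

In characteristic $0$ one takes $R'$ to be the cyclic cover associated with $K_R$. This cover is \'etale in codimension one, hence terminal, and it is Cohen--Macaulay by \cite{Elk81}. It is therefore Gorenstein, and Reid's analysis of its hyperplane sections applies.

Both steps can fail in residue characteristic $p$. If $p$ divides the index, then a cyclic cover may be more singular than its base. Kawamata found log terminal surfaces in characteristics $2$ and $3$ whose general index one covers are not log terminal \cite[Example 5]{Kaw99}. The second failure is more serious. Klt threefolds are Cohen--Macaulay when $p>5$ \cite{ABL22,BK23,Bhu25}, but Totaro constructed terminal threefold singularities that are not Cohen--Macaulay for each of $p=2,3,5$, in both equal and mixed characteristic \cite{Tot19,Tot24}. No split finite extension of such a ring is Cohen--Macaulay, so cyclic covers cannot prove Theorem~\ref{thm.A}.

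Surfaces suggest what to expect. Carvajal-Rojas, Ma, Polstra, Schwede and Tucker proved that strictly Henselian rational double points of mixed characteristic $(0,p>5)$ have split regular covers, and they used cyclic covers to extend this to BCM-regular surfaces \cite{CMPST}. They also showed that a split regular cover need not exist for small $p$. In equal characteristic, however, Artin had found regular covers of all rational double points, split or not \cite{Art77}. We show that giving up the splitting also removes the obstruction in dimension three.

We deduce Theorem~\ref{thm.A} from a result on all klt singularities, with arbitrary residue fields. If $s=(s_1,\dots,s_n)$ is a set of variables, then $R(s)$ denotes the localization of $R[s]$ at $\m R[s]$.

\begin{Theoremx}\label{thm.B}
Let $R$ be an excellent klt local ring of dimension $3$ with a dualizing complex and with residue characteristic $p>0$. Then there are variables $s$ and a finite extension of normal local domains $R(s)\subset S$ with the following properties.
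\begin{enumerate}
\item $S$ is Gorenstein, and its singularities are canonical and rational.
\item $\Spec S\to\Spec R$ is flat with regular fibers over the part of the punctured spectrum where $K_R$ is Cartier.
\item If $R$ is terminal, then $S$ is terminal and compound Du Val.
\end{enumerate}
\end{Theoremx}

The ring $S$ is built from one $\mathbb G_m$-torsor and a tower of $\mathbb G_a$-torsors. The following example shows how the additive group enters.

\begin{example}
Let $k$ have characteristic $2$, and let $\mathbb Z/2$ act by inversion on the local ring $\wt R$ of $\mathbb G_m^3$ at the identity. The ring of invariants $R$ is terminal but not Cohen--Macaulay \cite[Theorem 5.1]{Tot19}. Extend the action to $\wt R[t]$ by $t\mapsto t+1$. Over the punctured spectrum of $R$, the quotient of $\Spec\wt R[t]$ is a nontrivial $\mathbb G_a$-torsor. The ring of functions on this torsor is $\wt R[t]^{\mathbb Z/2}$. It is finite over $R[s]$, where $s=t^2+t$, and it is regular because the extended action is free.
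\end{example}

In general, torsors kill the local cohomology $H^2_\m(R)$ without decreasing discrepancies, but they may create new local cohomology. The main work is to show that some finite tower leaves none. We use neither the minimal model program nor vanishing theorems for del Pezzo surfaces. The idea of converting a failure of vanishing into a torsor with more negative canonical class is familiar from \cite{Eke88,Mad16}. The induction on crepant divisors follows \cite{Rei80} and Shokurov's notion of difficulty \cite{Sho85}.

As an application of Theorem~\ref{thm.B}, we obtain small Cohen--Macaulay algebras.

\begin{Theoremx}\label{thm.C}
Every complete klt local ring of dimension $3$ with algebraically closed residue field of characteristic $p>0$ has a finite extension which is a normal Gorenstein domain.
\end{Theoremx}

This fails for log canonical singularities. In characteristic $p$, the completed cone over an abelian surface has no finite Cohen--Macaulay extension \cite{Bha14}.

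Thus the failure of the Cohen--Macaulay property for klt threefolds always disappears on a cover. Two questions remain. We do not know whether the ring in Theorem~\ref{thm.C} can always be chosen canonical, and we do not give an analogue of Mori's list for $p\le5$.

\section{Preliminaries}

\subsection{Threefold singularities}
All rings are excellent and have dualizing complexes, and the singularities we study have residue characteristic $p>0$. We write $U_R$ for the punctured spectrum of a local ring $R$.

Let $(R,\m)$ be a normal $\mathbb Q$-Gorenstein local domain. A \emph{divisor over $R$} is a normalized discrete valuation $w$ of $\Frac R$ whose valuation ring $\cO_w$ is essentially of finite type over $R$. We denote its discrepancy by $a_R(w)$, and we put $A_R(w)=a_R(w)+1$ and $A_R(ew)=eA_R(w)$. By the dimension formula, the restriction of a divisor along an extension essentially of finite type is trivial or a multiple of a divisor. We follow \cite{Kol13} for the terms klt, canonical and terminal. Terminal rings are regular in codimension $2$.

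We say that $R$ has \emph{index one} if $\omega_R\cong R$; it need not be Cohen--Macaulay. For $R$ canonical of dimension at most $3$, let $\nu(R)$ be the number of divisors centered at $\m$ that are \emph{crepant}, that is, have discrepancy $0$. This number is finite, since all such divisors appear on any resolution. We use the following results.

\begin{enumerate}
\item[(F1)] Log resolutions exist in dimension at most $3$ \cite{CP19,CJS20}.
\item[(F2)] If $\dim R=3$, then every class in $H^1(U_R,\cO)=H^2_\m(R)$ vanishes on a finite extension of $R$. In equal characteristic this is \cite{HH92}. In mixed characteristic, $R^+/pR^+$ is Cohen--Macaulay over $R/pR$ by \cite[Theorem 1.1]{Bha20}. Hence $p$ acts injectively on the torsion module $H^2_\m(R^+)$, which must be zero.
\item[(F3)] If $X$ is normal, and proper and birational over a normal surface singularity, then $H^1(X,\omega_X\otimes L)=0$ for every nef line bundle $L$. For regular $X$ see \cite[Theorem 10.4]{Kol13}. The normal case follows by pushing forward from a resolution.
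\end{enumerate}

On the minimal resolution of a normal Gorenstein surface singularity, the relative canonical divisor is $-Z_K$, with $Z_K$ effective and anti-nef. Either $Z_K=0$ or $Z_K$ contains every exceptional curve. The first case occurs exactly when the singularity is canonical, that is, regular or a rational double point. In that case the resolution has $H^1(\cO)=0$.

The next estimate is proved in characteristic $0$ in \cite{Li18}. The same argument works in general.

\begin{lemma}\label{lem.Izumi}
Let $R$ be canonical of dimension $3$. There is a constant $c>0$ such that $v(f)\le cA_R(v)\ord_\m(f)$ for all $0\neq f\in R$ and all divisors $v$ centered at $\m$.
\end{lemma}
\begin{proof}
Choose a resolution $Y$ whose closed fiber is a divisor with regular components $E_i$. By Izumi's theorem \cite{Ree89,HS01}, the numbers $\ord_{E_i}(f)$ are bounded by a fixed multiple of $\ord_\m(f)$. Write $\operatorname{div}_Y(f)=D+\sum\ord_{E_i}(f)E_i$. If $\xi\in E_j$ is a closed point and $L$ is very ample on $E_j$, then
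\[
\ord_\xi(D)\le D|_{E_j}\cdot L=-\sum_i\ord_{E_i}(f)\,(E_i|_{E_j}\cdot L).
\]
Hence $\ord_\xi(f)\le c\ord_\m(f)$, with $c$ independent of $\xi$ and $f$. By semicontinuity this holds at every point of the closed fiber.

Let $\xi$ be the center of $v$ on $Y$. The quadratic transforms $(\cO_l,\m_l)$ of $\cO_{Y,\xi}$ along $v$ end with $\cO_N=\cO_v$. The orders of the strict transforms of $f$ do not increase, and $a_Y(v)=\sum_{l<N}(\dim\cO_l-1)v(\m_l)$. Thus
\[
v(f)\le\ord_\xi(f)\Big(1+\sum_{l<N}v(\m_l)\Big)\le\ord_\xi(f)A_Y(v).
\]
Finally $A_Y(v)\le A_R(v)$, because $R$ is canonical.
\end{proof}

\subsection{Generic hyperplane sections}\label{ss.generic}
Let $S$ be canonical of index one and dimension $3$, and let $J=(g_1,\dots,g_m)$ be primary to the maximal ideal. Adjoin $3m$ variables to form $S^\sharp=S(b_{kl})$, and put
\[
x=\sum b_{1l}g_l,\qquad y=\sum b_{2l}g_l,\qquad z=\sum b_{3l}g_l.
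\]
Define $B=H^0(U_{S^\sharp}\cap V(x),\cO)$ and $C=B/(y)$. The module $H=H^1(U_{S^\sharp},\cO)$ has finite length, and it vanishes exactly when $S$ is Cohen--Macaulay. There is an exact sequence
\begin{equation}\label{eq.section}
0\to S^\sharp/(x)\to B\to H\xrightarrow{\ x\ }H\to H^1(U_B,\cO).
\end{equation}

\begin{lemma}\label{lem.sections}
Let $Y\to\Spec S$ be proper and birational, with $Y$ normal and $J\cO_Y=\cO_Y(1)$ invertible. Regard $x,y,z$ as sections of $\cO(1)$ on $Y^\sharp=Y\times_S\Spec S^\sharp$.
\begin{enumerate}
\item $B$ is a normal Gorenstein local domain of dimension $2$, and $C$ is a Gorenstein local domain of dimension $1$.
\item The zero scheme $X\subset Y^\sharp$ of $x$ is normal, is regular if $Y$ is, and is proper and birational over $\Spec B$. For each exceptional curve $F\subset X$, the valuation $\ord_F$ restricts to a divisor $w$ of $Y$, and $a_B(F)=a_S(w)-w(J)$.
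\item Suppose that $Y$ is the normalized blowup of $J$. Then the zero scheme of $x,y$ is the spectrum of the normalization $\overline C$. Its closed points $P$ correspond bijectively to the exceptional divisors $w$ of $Y$, and $\ord_P$ restricts to $w$. Moreover $\ord_P(z)=w(J)$, and the conductor $\mathfrak c$ of $C$ satisfies
\[
\ord_P(\mathfrak c)=2w(J)-a_S(w).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The $g_l$ generate $\cO_Y(1)$. Hence both zero schemes are localizations of vector bundles over $Y$. In particular they are integral and normal, and their maps to $Y$ are flat with regular fibers. The same is true over $U_S$. By \eqref{eq.section}, $B$ is the normalization of $S^\sharp/(x)$. It is local by Grothendieck's connectedness theorem, applied to the completion of $S^\sharp$ \cite[XIII, 2.1]{SGA2}.

Let $\theta$ generate $\omega_S$. The residue of $\theta/x$ generates $\omega_B$ on $U_B$, hence everywhere. Thus $B$ and $C$ are Gorenstein, and the residue of $\theta/xy$ generates $\omega_C$. The ring $C$ is a domain because its punctured spectrum is integral. Computing the order of the first residue on $X$ gives (2).

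For (3), the closed fiber of $Y$ is projective of pure dimension $2$, with $\cO(1)$ ample. Two generic sections meet it in one point over the generic point of each component, and three generic sections have no common zero. So the zero scheme of $x,y$ is finite over $C$, and it is $\Spec\overline C$. The residue of $\theta/xy$ has order $a_S(w)-2w(J)$ at $P$. The last formula now follows from $\omega_{\overline C}=\mathfrak c\,\omega_C$.
\end{proof}

\subsection{Generic cyclic covers}
Kawamata's examples do not arise if the unit in the definition of the cyclic cover is taken to be a variable.

\begin{proposition}\label{prop.cyclic}
Let $R$ be klt of dimension $3$. There is a finite local extension $R(s)\subset R_1$, with $s$ a single variable, such that $R_1$ is canonical of index one. It is essentially smooth over the locus where $K_R$ is Cartier. If $R$ is terminal, then so is $R_1$.
\end{proposition}
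\begin{proof}
Write $K_R=\operatorname{div}(\theta)$ and let $r$ be its index. Let $g$ generate $R(rK_R)$, and put $s=gt^r$. The normal domain $\bigoplus_{i\in\mathbb Z}R(iK_R)t^i$ is finite over $R[s^{\pm1}]$. Its homogeneous elements of degree not divisible by $r$ are nilpotent modulo $\m$. Therefore its base change $R_1$ to $R(s)$ is local.

Where $K_R$ is Cartier, the graded ring defines a $\mathbb G_m$-torsor. It follows that $t^{-1}\theta\wedge dt/t$ generates $\omega_{R_1}$ in codimension one, hence everywhere. Up to the unit $s$, its $r$th power is $g\theta^r\otimes(dt/t)^r$.

Let $w'$ be a divisor over $R_1$ with restriction $ew\neq0$. The closed fiber of $\mathbb P^1_{\cO_w}$ and the sections $t=0,\infty$ form a log canonical pair. Hence $A_{R_1}(w')\ge eA_R(w)>0$. Divisors with trivial restriction are centered on the regular generic fiber. So $R_1$ is klt of index one, and thus canonical. If $R$ is terminal, then $U_{R_1}$ is regular and the same inequality shows that $R_1$ is terminal.
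\end{proof}

\section{Additive covers of canonical singularities}\label{sec.additive}

Throughout this section $(R,\m)$ is a normal local domain of dimension $2$ or $3$, with fraction field $K$ and punctured spectrum $U$. For a finite normal field extension $\wt K/K$, a tilde denotes normalization in $\wt K$.

A \emph{unipotent bundle} is a vector bundle together with a finite filtration whose graded pieces are identified with $\cO$. An \emph{adapted basis} is a basis lifting the generators $1$ of the graded pieces. Duals, tensor products and extensions of unipotent bundles are unipotent.

Consider a tower $T=T_n\to\dots\to T_0=U$ of $\mathbb G_a$-torsors. We say that $\wt K$ \emph{splits} it if its pullback to $\wt U$ is the trivial tower $\wt U\times\mathbb A^n$, with coordinates $t_1,\dots,t_n$. In dimension $3$, every tower is split by some $\wt K$. This follows by induction from (F2), since $H^1(\wt U\times\mathbb A^i,\cO)=H^1(\wt U,\cO)[t_1,\dots,t_i]$. We only consider towers that are split by some $\wt K$.

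\begin{lemma}\label{lem.cover}
The ring $\cO(T)=H^0(T,\cO)$ is finite over a polynomial ring $R[s_1,\dots,s_n]$, and $\mathfrak P=\sqrt{\m\cO(T)}$ is prime. The normal local domain $S=\cO(T)_{\mathfrak P}$ equals $\cO(T)\otimes_{R[s]}R(s)$, and $U_S$ is a localization of $T$. The pushforward of $\cO_{U_S}$ to $U_{R(s)}$ is a unipotent bundle.
\end{lemma}
\begin{proof}
Let $s_i\in\cO(T_i)$ be the norm of $t_i$ for the extension $\wt K/K$. It is monic of positive degree in any local fiber coordinate of $T_i\to T_{i-1}$. Hence $\wt R[t]$ is finite over $R[s]$, and so is its subring $\cO(T)$.

The group $\Aut(\wt K/K)$ acts on $\wt R[t]$, fixes $\cO(T)$, and permutes the minimal primes of $\m\wt R[t]$ transitively. So $\mathfrak P$ is prime, and it is the only prime over $\m R[s]$. Since $T$ is affine over the quasi-affine scheme $U$, it is the preimage of $U$ in $\Spec\cO(T)$.

Finally, $s_i$ defines a finite flat map $T_i\to T_{i-1}\times\mathbb A^1$. Filtering by degree in the fiber coordinate makes the pushforward of $\cO$ unipotent. The last assertion follows by composing these maps.
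\end{proof}

We call $S$ the \emph{additive cover} of $R$ defined by $T$. The trivial tower gives $R(s)$. The form $\mu=dt_1\wedge\dots\wedge dt_n$ is unchanged by triangular changes of coordinates. It therefore descends to a generator of $\omega_{T/U}$. The following lemma controls its order along divisors.

\begin{lemma}\label{lem.DVR}
Let $D\subset D'$ be a local extension of discrete valuation rings, essentially of finite type, with ramification index $e$ and fraction fields $K\subset L$. Suppose that $L\otimes_K\wt K=\wt K(t_1,\dots,t_n)$, that the $t_i$ are integral over $D'$, and that $\mu=dt_1\wedge\dots\wedge dt_n$ belongs to $\Omega^n_{L/K}$. Let $d$ be the order of $\mu$ as a rational section of $\omega_{D'/D}$. Then $d\ge e-1$.

If $d=0$, then $D'\otimes_D\wt D$ is the semilocalization of $\wt D[t]$ at the generic points of its closed fibers. In particular it is normal, and $D'$ is uniquely determined.
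\end{lemma}
\begin{proof}
The ring $D'\otimes_D\wt D$ is a Gorenstein domain of dimension $1$. Let $N$ be its normalization and $\mathfrak c$ the conductor. Then
\[
\omega_{N/\wt D}=\mathfrak c\cdot(\omega_{D'/D}\otimes_D\wt D).
\]
The localizations of $N$ at maximal ideals are divisors over the regular ring $\wt D[t]$. The orders of $\mu$ in $\omega_{N/\wt D}$ are their discrepancies, which are nonnegative. Hence $d\ge0$.

If $d=0$, then $\mathfrak c$ is the unit ideal and all these discrepancies vanish. So the divisors are components of closed fibers of $\Spec\wt D[t]$. Every closed fiber occurs, by faithful flatness. This proves the last assertions, since $D'=N\cap L$.

For the sharper bound, adjoin to $K$ and $L$ an $m$th root of a uniformizer of $D$, with $m$ prime to $ep$. Both extensions are totally and tamely ramified of degree $m$, and the hypotheses persist. Let $d_m\ge0$ be the new order of $\mu$. Transitivity of dualizing modules gives $md+(m-1)=d_m+e(m-1)$. Letting $m\to\infty$ gives $d\ge e-1$.
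\end{proof}

\begin{proposition}\label{prop.discrepancy}
Let $R$ be canonical of index one, and let $S$ be an additive cover. Then $S$ is canonical of index one, and it is terminal if $R$ is. For every divisor $w'$ centered at the closed point of $S$,
\[
A_S(w')\ge A_R(w'|_K).
\]
Restriction is an injection on crepant divisors centered at the closed points. In particular $\nu(S)\le\nu(R)$.
\end{proposition}
\begin{proof}
If $\theta$ generates $\omega_R$, then $\theta\wedge\mu$ generates $\omega_S$. Since $U_S\to U$ is essentially smooth, only divisors centered at the closed point need attention. Write $w'|_K=ew$, and apply Lemma~\ref{lem.DVR} to $\cO_w\subset\cO_{w'}$. We get
\[
a_S(w')=e\,a_R(w)+d\ge e\,a_R(w)+e-1.
\]
If $w'$ is crepant, then $a_R(w)=d=0$ and $e=1$, and $w'$ is determined by $w$.
\end{proof}

When no crepant divisor is lost, the bundles trivialized by the cover extend over crepant models.

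\begin{proposition}\label{prop.extend}
In the situation of Proposition~\ref{prop.discrepancy}, suppose that $\nu(S)=\nu(R)$. Let $V$ be a unipotent bundle on $U$ that has an adapted basis on $U_S$ and on some $\wt U$. Let $Y\to\Spec R$ be proper, birational, crepant and an isomorphism over $U$, with $Y$ normal. Then $V$ extends to a unipotent bundle outside a closed subset of $Y$ of codimension at least $3$.
\end{proposition}
\begin{proof}
We may assume that $\wt K$ also splits the tower defining $S$. Let $D$ be a local ring of a normal birational model of $\Spec R$. Let $\Lambda_D\subset V_K\otimes\wt K$ be the $\wt D$-span of an adapted basis of $V$ over $\wt U$. Call $V$ \emph{unramified at $D$} if $\Lambda_D$ has an adapted basis contained in $V_K$.

This condition is open, and it holds over $U$. Two such bases differ by a unitriangular matrix over $K\cap\wt D=D$. So $V$ extends to a unipotent bundle on the locus where it is unramified. If $\wt D$ is free over $D$, faithful flatness shows that the condition is equivalent to
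\begin{equation}\label{eq.lattice}
M\otimes_D\wt D=\Lambda_D,\qquad\text{where }M=V_K\cap\Lambda_D.
\end{equation}

Suppose first that $D=\cO_w$, with $w$ crepant and centered at $\m$. By hypothesis $w$ has a crepant extension to $S$, with valuation ring $D'$. By Lemma~\ref{lem.DVR}, $D'\otimes_D\wt D$ is normal. Let $\Lambda'$ be the $D'$-span of an adapted basis over $U_S$. The two adapted bases differ by a matrix whose entries are integral over $S$. Therefore $\Lambda_D\otimes_DD'=\Lambda'\otimes_D\wt D$. Intersecting with $V_K\otimes_DD'$ and using flatness gives $M\otimes_DD'=\Lambda'$. Thus \eqref{eq.lattice} holds after tensoring with $D'$, and so it holds.

Suppose next that $D$ is regular of dimension $2$ and that $V$ is unramified at its height one primes. Then $\wt D$ and $M$ are reflexive over $D$, hence free. So \eqref{eq.lattice}, which holds in codimension one, holds.

Finally, let $D$ be the local ring of a codimension $2$ point of $Y$. It is canonical, so its minimal resolution is crepant. By the first two cases, $V$ is unramified at every point of this resolution. The resulting unipotent bundle has a global adapted basis, because $H^1(\cO)=0$ on the resolution. This basis differs from the one over $\wt U$ by a matrix whose entries are integral over the resolution, hence over $D$. So $V$ is unramified at $D$.
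\end{proof}

\section{Finite covers of klt singularities by Gorenstein schemes}\label{sec.Gorenstein}

In this section we prove parts (1) and (2) of Theorem~\ref{thm.B}. By Proposition~\ref{prop.cyclic} we may work with a ring $R$ that is canonical of index one and dimension $3$. We keep the notation $K$ and $U$. The argument has three steps.
\begin{itemize}
\item We build a sequence of additive covers, each killing the local cohomology of the previous one, and show that their maximal ideals almost stabilize (Lemmas~\ref{lem.tower} and~\ref{lem.stable}).
\item We deduce that some cover is Cohen--Macaulay or has a crepant blowup (Proposition~\ref{prop.dichotomy}).
\item In the second case we use induction on $\nu$ at the points of the blowup, and glue the results (Proposition~\ref{prop.glue}).
\end{itemize}

For a unipotent bundle $V$ on $U$, let $T_V$ be the scheme of adapted bases. It is a torsor under the group $G$ of unitriangular matrices. Choosing the basis vectors one at a time presents it as a tower of $\mathbb G_a$-torsors. Let $S_V$ be its additive cover.

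\begin{lemma}\label{lem.tower}
\begin{enumerate}
\item If $V\ne0$ and $H^1(U,V)=0$, then $S_V$ is Cohen--Macaulay.
\item There are unipotent bundles $V_1\subset V_2\subset\cdots$ with the following property. Put $S_j=S_{V_j}$. Then $S_{j+1}$ is an additive cover of $S_j$, and $H^1(U_{S_j},\cO)\to H^1(U_{S_{j+1}},\cO)$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal A_V$ be the pushforward of $\cO_{T_V}$ to $U$. Give the matrix entry in position $(a,b)$ weight $b-a$. Translation by $G$ changes a monomial by terms of smaller weight. So $\mathcal A_V$ is an increasing union of unipotent bundles.

If $H^1(V)=0$, it follows that $H^1(\mathcal A_V\otimes V)=0$. But $\mathcal A_V\otimes V$ is a nonzero free $\mathcal A_V$-module. Thus $H^1(T_V,\cO)=0$, and (1) follows by localization.

For (2), put $V_1=\cO$. The module $H^1(U,V_j)$ has finite length. Use a set of generators to define an extension $0\to V_j\to V_{j+1}\to\cO^{\oplus m}\to0$. The union $V_\infty$ then has $H^1(V_\infty)=0$. The forgetful maps $T_{V_{j+1}}\to T_{V_j}$ are towers of $\mathbb G_a$-torsors, and the argument for (1) gives $\varinjlim H^1(T_{V_j},\cO)=0$. Each $H^1(U_{S_j},\cO)$ is generated by finitely many classes from $H^1(T_{V_j},\cO)$. It therefore suffices to pass to a subsequence.
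\end{proof}

Fix such a sequence, and let $\m_j$ be the maximal ideal of $S_j$. The next proof is a quantitative form of Rees's multiplicity theorem \cite{Ree61}.

\begin{lemma}\label{lem.stable}
Suppose that $R$ has infinite residue field, and let $\varepsilon>0$. There is an index $i$ such that
\[
w(\m_i)-w(\m_j)\le\varepsilon A_R(w|_K)
\]
for all $j\ge i$ and all divisors $w$ over $S_j$ centered at $\m_j$.
\end{lemma}
\begin{proof}
Let $\wt K$ split $T=T_{V_j}$, so that $\cO(T)\subset\wt R[G]$ equivariantly. The radical $\mathfrak P$ of $\m\cO(T)$ is stable under the coaction of $G$, because $G$ is smooth. Hence $\mathfrak P\wt R[G]$ is stable under translations. Such an ideal is extended from its image $I_j\subset\wt R$ under evaluation at the identity. Since $I_j=\mathfrak P\wt R[G]\cap\wt R$, it is stable under $\Aut(\wt K/K)$.

For $i\le j$ we use a common $\wt K$, and then $\m\wt R\subset I_i\subset I_j$. Let $v=w|_K$. For every extension $\wt v$ of $v$ to $\wt K$ we have
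\[
w(\m_i)=\wt v(I_i),\qquad w(\m_j)=\wt v(I_j).
\]
Put $\delta=w(\m_i)-w(\m_j)$. The normalized multiplicities
\[
e_j=\lim_{n\to\infty}\frac{6\,\ell_R(\wt R/I_j^n)}{[\wt K:K]\,n^3}
\]
do not depend on $\wt K$. They form a nonincreasing sequence of nonnegative numbers. It is therefore enough to prove that
\begin{equation}\label{eq.Rees}
e_i-e_j\ge e(R)\Big(\frac{\delta}{cA_R(v)}\Big)^3,
\end{equation}
where $c$ is the constant of Lemma~\ref{lem.Izumi} and $e(R)$ is the multiplicity of $R$.

Choose $f\in I_j$ with $\wt v(f)=\wt v(I_j)$ for all of the finitely many $\wt v$. Suppose that $gf^n\in I_i^n$. Then $\wt v(g)\ge n\delta$ for all $\wt v$. So the $l$th coefficient of the characteristic polynomial of $g$ over $K$ has $v$-value at least $ln\delta$. By Lemma~\ref{lem.Izumi} it lies in $\m^{lN}$, where $N=\lfloor n\delta/cA_R(v)\rfloor$. Thus $g$ is integral over $\m^N\wt R$. Multiplication by $f^n$ now shows that
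\[
\ell_R(I_j^n/I_i^n)\ge\ell_R\big(\wt R\big/\,\overline{\m^N\wt R}\big).
\]
Since $\wt R$ is analytically unramified, the right side is asymptotic to $[\wt K:K]e(R)N^3/6$. This proves \eqref{eq.Rees}.
\end{proof}

\begin{lemma}\label{lem.curve}
Let $C$ be a Gorenstein local domain of dimension $1$ with infinite residue field and multiplicity $e(C)\ge3$. Then its conductor $\mathfrak c$ lies in $\m_C^2$.
\end{lemma}
\begin{proof}
Let $(u)$ be a reduction of $\m_C$. Then $\m_C\mathfrak c=u\mathfrak c$, so $\mathfrak c$ maps into the socle of $C/(u)$. This ring is Gorenstein of length at least $3$, so its socle lies in the square of its maximal ideal. Hence $\mathfrak c\subset(u)+\m_C^2$.

An element of $\mathfrak c\smallsetminus\m_C^2$ would therefore generate $\m_C\overline C$, giving $\mathfrak c=\m_C=\m_C\overline C$. Since $C$ is Gorenstein, we would get $e(C)=\ell(\overline C/\mathfrak c)=2\ell(C/\mathfrak c)=2$.
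\end{proof}

By a \emph{crepant blowup} of a local ring we mean the normalized blowup of an ideal primary to the maximal ideal, all of whose exceptional divisors are crepant.

\begin{proposition}\label{prop.dichotomy}
Suppose that $R$ has infinite residue field. Then some $S_j$ is Cohen--Macaulay or has a crepant blowup.
\end{proposition}
\begin{proof}
Suppose not. Choose $i$ as in Lemma~\ref{lem.stable} for $\varepsilon=1/10$. For $j\ge i$, apply Section~\ref{ss.generic} to $S_j$ and $J=\m_iS_j$. We use the same generators of $\m_i$ and the same elements $x,y,z$ for all $j$. This gives surfaces $B_j$, curves $C_j$, modules $H_j\neq0$, and normalized blowups $Y_j$. The maps $H_j\to H_{j+1}$ vanish, so \eqref{eq.section} shows that
\begin{equation}\label{eq.factor}
B_j\to B_{j+1}\quad\text{factors through}\quad S_{j+1}^\sharp/(x).
\end{equation}
The ring $S_{j+1}$ is finite over some $S_j(s)$. Hence every exceptional divisor of $Y_j$ lies under one of $Y_{j+1}$. It follows that $C_j\subset C_{j+1}$, and that every closed point of $\overline C_j$ lies under one of $\overline C_{j+1}$.

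\begin{claim}\label{clm.length}
The ring $C_j/(z)$ has length at most $2$ for all $j\ge i$.
\end{claim}
\begin{proof}[Proof of claim]
Let $P$ be a closed point of $\overline C_j$, let $w$ be the corresponding divisor, and put $a=a_{S_j}(w)$. By \eqref{eq.factor}, the image of $\m_{C_j}$ lies in $\m_{j+1}C_{j+1}$. Apply Lemma~\ref{lem.stable} to a divisor of $Y_{j+1}$ over $w$. Since $A_R(w|_K)\le a+1$, we obtain
\begin{equation}\label{eq.order}
\ord_P(\m_{C_j})\ge w(J)-\frac{a+1}{10}.
\end{equation}
Suppose that $e(C_j)\ge3$. Lemmas~\ref{lem.sections} and~\ref{lem.curve} give $2w(J)-a\ge2\ord_P(\m_{C_j})$. With \eqref{eq.order} this yields $a\le(a+1)/5$, so $a=0$. As this holds for every $w$, the blowup $Y_j$ is crepant, contrary to our assumption.

So $e(C_j)\le2$. The conductor has nonnegative order, so $a+1\le3w(J)$. Thus \eqref{eq.order} gives $\ord_P(\m_{C_j})\ge\frac7{10}\ord_P(z)$. Summing over $P$, weighted by residue degrees, gives $\ell(C_j/(z))\le\frac{10}7e(C_j)<3$.
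\end{proof}

\begin{claim}\label{clm.onedivisor}
For $j\ge i$, the blowup $Y_j$ has a single exceptional divisor $w$, and $w(J)=1$.
\end{claim}
\begin{proof}[Proof of claim]
By \eqref{eq.section}, the map $H^1(U_{B_j},\cO)\to H^1(U_{B_{j+1}},\cO)$ kills the nonzero submodule $H_j/xH_j$. Its source and target are essential extensions of $B_j/(y,z)$ and $B_{j+1}/(y,z)$. So $C_j/(z)\to C_{j+1}/(z)$ is not injective. By Claim~\ref{clm.length},
\[
\m_{C_j}\subset zC_{j+1}\qquad\text{for all }j\ge i.
\]
Let $D=\Frac(C_j)\cap\bigcup_lC_l$. Every closed point of $\overline C_j$ lifts to each $\overline C_l$, so $D\subset\overline C_j$. Hence $D$ is finite over $C_j$ and lies in some $C_l$. The same lifting property shows that every maximal ideal of $D$ is the contraction of $\m_{C_l}$. Thus $D$ is local, and
\[
\m_D\subset zC_{l+1}\cap\Frac(C_j)=zD.
\]
So $D=\overline C_j$ is a discrete valuation ring with uniformizer $z$. Now use Lemma~\ref{lem.sections}(3).
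\end{proof}

\begin{claim}
The surface $B_j$ is canonical for $j\ge i$.
\end{claim}
\begin{proof}[Proof of claim]
Since $Y_j$ is not crepant, $a_{S_j}(w)\ge1$. Lemma~\ref{lem.sections}(2) gives a divisor $F$ over $B_j$ with $a_{B_j}(F)\ge0$ and $\ord_F(y,z)=1$. The function $y/z$ is nonconstant on $F$, since $y$ and $z$ generate an ample bundle there.

We may assume that $B_j$ is singular. Suppose that the center of $F$ on the minimal resolution is a closed point. There $y$ and $z$ are both divisible by a local equation $g$ of an exceptional curve. Since $\ord_F(y,z)=1$, one of $y/g$ and $z/g$ is a unit. Then $y/z$ is constant on $F$, a contradiction. So $F$ is a curve on the minimal resolution. It does not occur in $Z_K$, and hence $Z_K=0$.
\end{proof}

Restrict the tower defining $S_j^\sharp\subset S_{j+1}^\sharp$ to $U_{B_j}$. It is still split by a finite extension, and the functions $s_l$ of Lemma~\ref{lem.cover} restrict to monic functions. Its additive cover is therefore $H^0(U_{S_{j+1}^\sharp}\cap V(x),\cO)=B_{j+1}$. By Proposition~\ref{prop.discrepancy}, $\nu(B_{j+1})=\nu(B_j)$ for some $j\ge i$.

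A class in $H_j$ defines a unipotent bundle of rank $2$. Its restriction to $U_{B_j}$ has an adapted basis on $U_{B_{j+1}}$, and also on a finite extension, by (F2). By Proposition~\ref{prop.extend} it extends to the minimal resolution of $B_j$. There it splits, because $H^1(\cO)=0$. So $H_j\to H^1(U_{B_j},\cO)$ is zero. Then $H_j=xH_j$ by \eqref{eq.section}, and $H_j=0$. This is the desired contradiction.
\end{proof}

Call a unipotent bundle on a $3$-dimensional punctured spectrum \emph{Cohen--Macaulay} if it is nonzero and has $H^1=0$. Its sections then form a maximal Cohen--Macaulay module.

\begin{proposition}\label{prop.glue}
Let $Y\to\Spec R$ be a crepant blowup. Suppose that $\nu(S)=\nu(R)$ for every additive cover $S$ of $R$. Suppose also that, for each closed point $\xi\in Y$, the punctured spectrum $U_\xi$ of $\cO_{Y,\xi}$ carries a Cohen--Macaulay unipotent bundle. Then so does $U$.
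\end{proposition}
\begin{proof}
We have $\omega_Y\cong\cO_Y$. Let $J$ be the ideal blown up, and let $E$ be the closed fiber. Call an open subset of $Y$ \emph{large} if its complement is a finite set of closed points.

\begin{claim}\label{clm.H2}
If $\cV$ is a unipotent bundle on a large open subset $\iota\colon Y^\circ\to Y$, then $\iota_*\cV$ is coherent and $H^2(Y,\iota_*\cV)=0$.
\end{claim}
\begin{proof}[Proof of claim]
The sheaf $\iota_*\cV$ is filtered by ideal sheaves of finite colength. So it suffices to prove that $H^2(Y,\omega_Y)=0$. With $X\subset Y^\sharp$ as in Lemma~\ref{lem.sections}, there are exact sequences
\[
H^1(X,\omega_X(n))\to H^2(Y^\sharp,\omega(n))\to H^2(Y^\sharp,\omega(n+1)).
\]
The left term vanishes for $n\ge0$ by (F3). Serre vanishing and descending induction finish the proof.
\end{proof}

\begin{claim}\label{clm.unique}
If $\cV$ is a unipotent bundle on a large open subset $Y^\circ$, then $H^0(Y^\circ,\cV)=H^0(U,\cV)$. Consequently, an isomorphism over $U$ between two such bundles extends to $Y^\circ$.
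\end{claim}
\begin{proof}[Proof of claim]
It suffices to show that the sheaf $\cO_U/\cO_Y$ of polar parts along $E$ has no nonzero section over $Y^\circ$. Given such a section, let $d_F$ be its pole order along a component $F$ of $E$. Choose $F$ so that $\lambda=d_F/\ord_F(J)>0$ is maximal, and choose $n>0$ with $n\lambda\in\mathbb Z$.

If $f$ is a local representative, then $f^n$ is a local section of $\cO_Y(-n\lambda)$. Its restriction to $F$ is nonzero, and it does not change if a regular function is added to $f$. We obtain a nonzero section of an anti-ample line bundle on the projective surface $F$ minus finitely many points. This is impossible, as one sees on the normalization of $F$. For the last assertion, apply the first to the bundles of homomorphisms in both directions.
\end{proof}

Let $\Sigma$ be the finite set of points at which $Y$ is not Cohen--Macaulay, and let $\iota\colon Y^\circ\to Y$ be its complement. For $\xi\in\Sigma$, choose a Cohen--Macaulay unipotent bundle $V_\xi$ on $U_\xi$. After taking direct sums, these have a common rank $r$. If $\Sigma$ is empty, put $r=1$.

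We construct unipotent bundles $\cV_1\subset\dots\subset\cV_r$ on $Y^\circ$ that restrict to the given filtration of each $V_\xi$. Start with $\cV_1=\cO$. To pass from $\cV_l$ to $\cV_{l+1}$, lift the local extension classes using the exact sequence
\[
H^1(Y^\circ,\cV_l)\to\bigoplus_{\xi\in\Sigma}H^1(U_\xi,\cV_l)\to H^2(Y,\iota_*\cV_l)=0.
\]
The sheaf $\cM=\iota_*\cV_r$ is maximal Cohen--Macaulay. So is $\cM^\vee=\mathcal Hom(\cM,\omega_Y)$, and both sheaves are unipotent on $Y^\circ$.

We show that $H^1(Y,\cM)\to H^1(U,\cM)$ is surjective. A class in the target gives a unipotent bundle $V$ on $U$ that is an extension of $\cO$ by $\cM|_U$. By Proposition~\ref{prop.extend}, applied to $S_V$, it extends to a unipotent bundle on a large open subset of $Y^\circ$. By Claim~\ref{clm.unique}, the extended bundle is still an extension of $\cO$ by $\cM$. Removing closed points does not change $H^1(\cM)$, since $\cM$ has depth $3$ at them. This proves surjectivity, and the same argument applies to $\cM^\vee$.

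Together with Claim~\ref{clm.H2}, this gives $H^2_E(Y,\cM^\vee)=0$. By Grothendieck duality and local duality, that module is Matlis dual to $H^1(Y,\cM)$. So $H^1(Y,\cM)=0$, and surjectivity gives $H^1(U,\cM)=0$.
\end{proof}

\begin{theorem}\label{thm.unipotent}
Let $R$ be canonical of index one and dimension $3$. For some finite set of variables $s$, there is a Cohen--Macaulay unipotent bundle on $U_{R(s)}$.
\end{theorem}
\begin{proof}
If the conclusion holds for an additive cover of $R$, then it holds for $R$. Indeed, the finite pushforward of Lemma~\ref{lem.cover} preserves unipotent bundles and their cohomology, also after adjoining more variables.

Suppose that $R$ is a counterexample with $\nu(R)$ minimal. Every additive cover of $R$ is then a counterexample, and has the same $\nu$ by Proposition~\ref{prop.discrepancy}. We may therefore replace $R$ by additive covers at will. None of them is Cohen--Macaulay. After adjoining a variable and applying Proposition~\ref{prop.dichotomy}, we may assume that $R$ has a crepant blowup $Y$.

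For each closed point $\xi\in Y$, the ring $\cO_{Y,\xi}$ is canonical of index one and dimension $3$. Moreover $\nu(\cO_{Y,\xi})<\nu(R)$, because $Y$ extracts at least one crepant divisor. So the theorem holds for these rings, and only finitely many of them are not Cohen--Macaulay.

When $R$ is replaced by $R(s)$, the local rings of $Y$ that are not Cohen--Macaulay are replaced by the rings $\cO_{Y,\xi}(s)$. With enough variables, the hypotheses of Proposition~\ref{prop.glue} therefore hold. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}, parts (1) and (2)]
Let $R$ be klt, and let $R_1$ be given by Proposition~\ref{prop.cyclic}. Theorem~\ref{thm.unipotent} gives a Cohen--Macaulay unipotent bundle $V$ for some $R_1(s')$. Put $S=S_V$. This ring is finite over some $R(s)$, and (2) holds by construction.

By Lemma~\ref{lem.tower}(1) and Proposition~\ref{prop.discrepancy}, $S$ is Cohen--Macaulay and canonical of index one. So it is Gorenstein. Excellent Cohen--Macaulay klt threefolds have rational singularities by \cite{BKR25}. Note also that $S$ is terminal if $R$ is.
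\end{proof}

\section{Finite covers of terminal singularities by compound Du Val points}\label{sec.cDV}

We first finish the proof of Theorem~\ref{thm.B}, and then remove the variables. The following lemma is due to Reid in characteristic $0$; see \cite{Tan23} for Gorenstein terminal singularities in positive characteristic. We include a proof for excellent rings. Theorem~\ref{thm.B}(3) follows from it on replacing $S$ by $S^\sharp$.

\begin{lemma}\label{lem.cDV}
Let $S$ be Gorenstein and terminal of dimension $3$, and apply Section~\ref{ss.generic} to its maximal ideal. Then $B=S^\sharp/(x)$ is regular or a rational double point.
\end{lemma}
\begin{proof}
Suppose that $Z_K\ne0$ on the minimal resolution of $B$. Put $Z=\sum\ord_F(\m_B)F$, a nonzero anti-nef cycle. Apply Lemma~\ref{lem.sections}(2) to a log resolution of the maximal ideal of $S$. Since $S$ is terminal, every coefficient of $D=Z-Z_K$ is positive. It follows that
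\[
H^0(\cO(-Z))=H^0(\cO(-Z_K))=\m_B.
\]
By (F3), $H^1(\cO(-Z_K))=0$. Hence $H^0(\cO_{Z_K})$ is the residue field.

By (F3) again, $H^1(\cO(-Z))=H^1(\cO_{Z_K}(-Z))$. This is dual to $H^0(\cO_{Z_K}(Z))$, because $\omega_{Z_K}$ is trivial. A general $f\in\m_B$ generates $\cO(-Z)$ at the generic points of $Z_K$. Multiplication by $f$ therefore embeds $H^0(\cO_{Z_K}(Z))$ in the field $H^0(\cO_{Z_K})$. If the image were nonzero, then $\cO_{Z_K}(Z)$ would be trivial, contradicting $Z^2<0$. So $H^1(\cO(-Z))=0$.

Thus the quotient $\cO_D(-Z_K)$ of $\cO(-Z_K)$ by $\cO(-Z)$ has no cohomology. But Riemann--Roch gives $\chi(\cO_D(-Z_K))=-D\cdot Z/2>0$, a contradiction.
\end{proof}

From now on $k$ is algebraically closed of characteristic $p$. We need a form of the local Bertini theorem; compare \cite{Fle77,OS15}.

\begin{lemma}\label{lem.Bertini}
Let $(A,\mathfrak q,k)$ be a complete normal Cohen--Macaulay local domain of dimension $d\ge3$. Let $g_1=p,g_2,\dots,g_m$ generate $\mathfrak q$. If $b\in W(k)^m$ has general reduction and $h=\sum b_lg_l$, then $A/(h)$ is normal. It is regular at each of its nonclosed points at which $A$ is regular.
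\end{lemma}
\begin{proof}
The module of continuous differentials of $A$ over $W(k)$ is generated by the $dg_l$. Its rank is $d$ in equal characteristic and $d-1$ in mixed characteristic. At a point $\xi\neq\mathfrak q$, the equations $h(\xi)=0$ and $dh(\xi)=0$ thus impose at least $\dim\overline{\{\xi\}}$ independent linear conditions on the coefficients. At the generic point in mixed characteristic, the generator $p$ supplies the extra condition.

The solutions form a constructible subset of $U_A\times\mathbb A^m$. By the dimension formula, its closure in $\Spec A\times\mathbb A^m$ meets the closed fiber in dimension less than $m$. A section $b$ with general reduction misses this closure. This proves the assertion about regularity. A general $h$ also avoids the nonmaximal minimal primes of the singular locus, so Serre's criterion gives normality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
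Let $R(s_1,\dots,s_n)\subset S$ be as in Theorem~\ref{thm.B}. Let $\cW$ be the normalization of $\Spec R[s]$ in $\Frac S$. Its reduced closed fiber $O$ is an integral $k$-variety of dimension $n$, and $S$ is the local ring of $\cW$ at the generic point of $O$. Shrink $\cW$ around that point so that $\cW$ is Gorenstein and $O$ is smooth.

For a closed point $o\in O$, the ring $\widehat\cO_{\cW,o}$ has dimension $n+3$. Apply Lemma~\ref{lem.Bertini} $n$ times to obtain
\[
R'=\widehat\cO_{\cW,o}/(h_1,\dots,h_n),
\]
where the $h_l$ restrict to coordinates on $O$. This is a normal Gorenstein domain of dimension $3$, and $R'/\m R'$ has finite length. Since $R$ is complete, $R'$ is finite over $R$. The map $R\to R'$ is injective by dimension.
\end{proof}

For Theorem~\ref{thm.A}, we must check that this specialization preserves rational double points. The difficulty is that the function field of $O$ is imperfect. We use the following test, which comes from Lipman's analysis of double points \cite[\S24]{Lip69}; see also \cite[\S3]{CMPST}.

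Let $Q$ be a regular local ring with parameters $x,y,z$ and residue field $\kappa$, and let $Q/(f)$ be normal of multiplicity $2$. Forms below are taken over $\kappa$.
\begin{enumerate}
\item If the quadratic form of $f$ is not a scalar multiple of a square, the test \emph{succeeds}. Otherwise, arrange that it is $x^2$.
\item Consider the cubic form of $f$ modulo $x$. If it is zero, the test \emph{fails}. If it is not a scalar multiple of a cube, the test succeeds. Otherwise, arrange that it is a multiple of $y^3$.
\item Give $x,y,z$ the weights $3,2,1$. Modulo monomials of weight at least $6$, we have $f\equiv\alpha xz^2+\beta z^4+\gamma yz^3+\delta z^5$. If $X^2+\alpha X+\beta$ is not a square over $\kappa$, the test succeeds. Otherwise, add a multiple of $z^2$ to $x$ so that $\alpha=\beta=0$.
\item The test succeeds if $\gamma$ or $\delta$ is a unit, and fails otherwise.
\end{enumerate}
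If the test fails, then one or two point blowups produce a nonnormal surface. So $Q/(f)$ is not rational, by \cite[Proposition 8.1]{Lip69}. If $\kappa$ is algebraically closed and the test succeeds, then $Q/(f)$ is a rational double point. The four steps give types $\mathrm A$, $\mathrm D$, $\mathrm E_6$, and $\mathrm E_7$ or $\mathrm E_8$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm.A}]
We keep the notation of the proof of Theorem~\ref{thm.C}. By Theorem~\ref{thm.B}(3), there is $t\in S$ such that $S/(t)$ is regular or a rational double point. After shrinking, $t$ is a function on $\cW$, its zero scheme $\cW'$ is normal, and both $\cW$ and $\cW'$ are regular outside $O$. Apply Lemma~\ref{lem.Bertini} to $\cW$ and $\cW'$ simultaneously. Then $U_{R'}$ is regular and $R'/(t)$ is normal.

If $S/(t)$ is regular, then so is $R'/(t)$ for general $o$. Otherwise, after shrinking again, $\cW'$ is a hypersurface $f=0$ in a regular scheme. In that scheme $O$ has ideal $I=(x,y,z)$, and $f\in I^2$. Note that $p\in I$. The surface $R'/(t)$ is defined by $f$ in a regular slice with parameters $x,y,z$, whose tangent space is general among those transverse to $O$.

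Run the test at the generic point of $O$, over $\kappa=k(O)$. It succeeds. We may assume that its coordinate changes are defined at $o$, and we use them on the slice as well. For general $o$, the test on the slice succeeds at the same step, unless the form at that step becomes a power over $\overline\kappa$. There are three cases in which this happens.

Each case involves a coefficient $a\notin\kappa^p$. As $k$ is perfect, we may choose $o$ so that $da\ne0$ on $O$ at $o$. Write $a=a_0^p+\tau$, with $a_0\in W(k)$ and $\tau(o)=0$. As the slice varies, the linear part of $\tau$ runs through all linear forms in $x,y,z$.

\smallskip
\noindent\underline{Case 1}: $p=2$, and in step (1) we have $f\equiv x^2+ay^2+bz^2$ modulo $I^3$.

Write also $b=b_0^2+\tau'$, and replace $x$ by $x+a_0y+b_0z$. The cubic form on the slice is $\tau y^2+\tau'z^2$ plus a form independent of the slice. Tilt the slice in one direction along which $da\neq0$. This changes the cubic by $\ell\cdot(y^2+\lambda z^2)$, with $\lambda$ fixed and $\ell$ an arbitrary linear form in $y,z$. The cubes form an irreducible closed cone of dimension $2$ that is not a plane, so it contains no affine plane. Hence a general slice succeeds at step (2).

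\smallskip
\noindent\underline{Case 2}: $p=3$, and in step (2) the cubic form is a multiple of $y^3+az^3$.

Replace $y$ by $y+a_0z$. On the slice, $\alpha$ is independent of the slice, while the term $\tau z^3$ makes $\beta$ general. So a general slice succeeds at step (3).

\smallskip
\noindent\underline{Case 3}: $p=2$, and in step (3) we have $\alpha=0$ and $\beta=a$.

Replace $x$ by $x+a_0z^2$. On the slice we get $\alpha=\beta=0$, and the term $\tau z^4$ makes $\delta$ general. So a general slice succeeds at step (4).

\smallskip
In every case $R'/(t)$ is a rational double point, and so $R'$ is compound Du Val.
\end{proof}

\end{document}
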